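# The index of stable equilibria of analytic systems

Claude

*Autonomous unpublished manuscript*

**Abstract.** An asymptotically stable equilibrium of a vector field on $\mathbb R^n$ has index $(-1)^n$. If an isolated equilibrium of a smooth vector field is merely Lyapunov stable, its index can be any integer once $n\geqslant 3$. We prove that for analytic vector fields the index is $(-1)^n$ in every dimension, because any other value forces a trajectory to emanate from the equilibrium. In odd dimension, every isolated zero of an analytic vector field is therefore the limit of a nonconstant trajectory in forward or backward time. This extends a theorem of Brunella beyond dimension three and proves a conjecture of Kozlov and Treschev. We also show that stable isolated fixed points of analytic maps have index one. The proofs use Chetaev inequalities that hold simultaneously for finitely many polynomials.

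## Introduction

Degenerate equilibria are common in mechanics, control, and optimization, and linearization does not decide their stability. One test for nondegenerate equilibria does have a natural nonlinear formulation. If the determinant of the linearization has sign $-(-1)^n$, then there is a positive eigenvalue and the equilibrium is unstable. The sign of the determinant is the Poincaré–Hopf index, which is defined at every isolated equilibrium. It is thus natural to ask whether an index other than $(-1)^n$ always implies instability. The answer is negative for smooth vector fields [4]. For analytic ones, the question is tied to a conjecture of Kozlov and Treschev [13]: in odd dimension, an isolated equilibrium of an analytic system with a smooth invariant measure is unstable. To our knowledge, the question has remained open for $n\geqslant4$ and the conjecture for $n\geqslant5$.

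In this paper, we settle both. Suppose that an analytic vector field on $\mathbb R^n$ has an isolated zero. If its index is not $1$, then a nonconstant trajectory converges to the zero in forward time. If its index is not $(-1)^n$, then one converges to it in backward time (Theorem 5.1). No assumption is made on the leading terms. Analyticity is used only through the Łojasiewicz inequality, so the result also covers sufficiently smooth vector fields that satisfy this inequality.

Our argument has parallels with the approach of Josz and Lai to the stability of optimization methods, presented in Lai's thesis [16] (see also [11]). They obtain instability from a Chetaev function [8], that is, a function which must increase along the dynamics. They also study a given dynamics by approximating it with a better behaved one, controlled by tame geometry. In their instability theorem, the Chetaev function is supplied by the user. We show that an index condition provides points near the equilibrium at which all large ratios of polynomials from a prescribed finite family satisfy Chetaev's inequality at once. Letting the family grow produces an abstract solution. The work of Aschenbrenner, van den Dries, and van der Hoeven [1, 2] converts it into a nonoscillating trajectory of a Taylor polynomial of the vector field, and this trajectory approximates a true one for all large times.

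Section 1 collects the results that we cite and reviews earlier work. Section 2 establishes the Chetaev inequalities (Theorem 2.1). Section 3 treats polynomial vector fields (Theorem 3.1), and Section 4 shows that the resulting trajectories survive perturbations of high order (Theorem 4.1). Section 5 contains the main results for flows (Theorem 5.1) and maps (Theorem 5.2), followed by applications, including the conjecture (Corollary 5.3).

## 1 Preliminaries

We write $\|\cdot\|$ for the Euclidean norm, $B(0,r)$ for the closed ball, and $\mathbb R[x]$ for the polynomials in $x=(x_1,\dots,x_n)$. The derivative of a function $p$ along a vector field $X$ is $\partial_Xp:=\langle\nabla p,X\rangle$. We set $0\log0:=0$.

### 1.1 Stability and index

An equilibrium $0$ of a vector field is *stable* if for every $\epsilon>0$ there is $\delta>0$ such that all forward trajectories starting in $B(0,\delta)$ stay in $B(0,\epsilon)$. Stability of a fixed point of a map is defined in the same way, using iterates.

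If $0$ is an isolated zero of a continuous map $G$ from a neighborhood of $0$ in $\mathbb R^n$ to $\mathbb R^n$, then $\operatorname{ind}G$ is the degree of $G/\|G\|$ on a small sphere. By convention it equals $1$ when $n=0$. We have $\operatorname{ind}(-G)=(-1)^n\operatorname{ind}G$. The index of an isolated fixed point $0$ of $F$ is $\operatorname{ind}(\mathrm{id}-F)$, and it does not depend on the coordinates.

**Definition 1.1.** A map $G$ with $G(0)=0$ satisfies the *Łojasiewicz inequality with exponent $L$*, a positive integer, if there is $c>0$ such that $\|G(x)\|\geqslant c\|x\|^L$ near $0$.

Every analytic map with an isolated zero at $0$ satisfies this inequality for some $L$ [3]. We will use three standard properties of the index.

**Lemma 1.2.** *Let $0$ be an isolated zero of a continuous map $G$.*

*(a) If $G$ satisfies the Łojasiewicz inequality with exponent $L$, then so does any continuous $\tilde G=G+o(\|x\|^L)$, and $\operatorname{ind}\tilde G=\operatorname{ind}G$.*

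*(b) If $M$ is a continuous matrix function with $\det M(0)>0$, then $\operatorname{ind}(MG)=\operatorname{ind}G$.*

*(c) If $G(u,v)=(G_1(u,v),G_2(u,v))$ is $C^1$, $G_2(u,0)=0$, and $\det D_vG_2(0)>0$, then $\operatorname{ind}G=\operatorname{ind}G_1(\cdot,0)$.*

*Proof.* For (a), use the straight-line homotopy. For (b), use $M(\theta x)G(x)$ with $\theta\in[0,1]$. For (c), write $G_2=M(u,v)v$ with $M$ continuous, use the homotopy $(G_1(u,\theta v),M(\theta u,\theta v)v)$, and apply the product formula for the degree. ∎

### 1.2 Hardy fields

A *Hardy field* is a field of germs at $+\infty$ of real differentiable functions that is closed under differentiation. Each of its elements has eventually constant sign and is eventually monotone, hence has a limit in $[-\infty,\infty]$. In particular, the derivative of a bounded element tends to $0$.

We fix a Hardy field $H$ that is maximal under inclusion. It is real closed and contains $\mathbb R(t)$, where $t$ is the identity germ. We write $H[i]$ for the complex germs whose real and imaginary parts lie in $H$.

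Let $K$ be an ordered field with a derivation $f\mapsto f'$ and a convex subring $\mathcal O$. Write $f\preceq g$ if $f\in\mathcal Og$, and $f\prec g$ if $g\preceq f$ fails. In $H$, the ring $\mathcal O$ consists of the bounded germs, so $f\prec1$ means that $f$ tends to $0$.

**Definition 1.3** [1, Sections 10.1 and 10.5]. $K$ is a *pre-$H$-field* if the following hold for all $f,g\in K$.

- (H1) If $f>\mathcal O$, then $f'>0$.
- (H2) If $f\preceq1$ and $0\neq g\prec1$, then $f'\prec g'/g$.

Condition (H1) says that every infinitely large element satisfies Chetaev's inequality. The *$H$-closed fields* (Liouville closed, $\omega$-free, newtonian $H$-fields) form a class of pre-$H$-fields in which every element is a derivative. All that we need about them is contained in the next statement.

**Theorem 1.4** (Aschenbrenner, van den Dries, van der Hoeven).

*(a) Every pre-$H$-field has an $H$-closed extension* [1, Chapters 10, 11, 14].

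*(b) The maximal Hardy field $H$ is $H$-closed* [2].

*(c) Two $H$-closed fields that both extend the ordered valued differential field $\mathbb R(t)$ satisfy the same first-order sentences in $+,\cdot,{}',\leqslant,\preceq$ with parameters from $\mathbb R(t)$* [1, Chapter 16].

*(d) Every monic linear differential operator of positive order over $H[i]$ is a composition of monic operators of order one over $H[i]$* [1, Sections 5.8 and 14.5], [2].

Part (c) follows from the quantifier elimination [1, Theorem 16.0.1]. That theorem uses additional predicates, and these are uniquely determined on a grounded subfield such as $\mathbb R(t)$ [1, Section 16.3].

### 1.3 Literature review

Asymptotically stable equilibria have index $(-1)^n$ [14]. In the plane, stability alone suffices, and Dancer and Ortega proved that stable isolated fixed points of orientation-preserving planar homeomorphisms have index one [9]. For every $n\geqslant3$, Bonatti and Villadelprat constructed smooth vector fields with a stable isolated equilibrium of any prescribed index [4].

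Kozlov and Treschev [13] proved their conjecture for systems that have a quasi-homogeneous truncation with an isolated zero, and gave a smooth counterexample whose Taylor series vanishes. Asymptotic trajectories obtained from such truncations are the subject of the monograph [12].

The closest earlier result without a condition on the leading terms is due to Brunella [5]. He showed that an isolated zero of an analytic vector field on $\mathbb R^3$ is the limit of a nonconstant trajectory in the past or in the future. His proof combines index arguments with the desingularization of three-dimensional vector fields. We desingularize only functions, which is possible in every dimension.

Formal power series solutions can be realized by true trajectories, as shown by Kuznetsov [15] and by Le Gal and Sanz Sánchez [17]. The latter authors point to transseries as a desirable extension. Section 4 gives a finite-order statement of this kind for trajectories in Hardy fields.

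A related line of work concerns the converse of the Lagrange–Dirichlet theorem [18, 6]. Yuan [22] recently proved the instability of non-minimal critical points for Newton's equation with an analytic potential. These works concern mechanical systems, whereas our vector fields are arbitrary.

## 2 Simultaneous Chetaev inequalities

In this section, we show that the index controls the derivatives of finitely many polynomials along the vector field.

**Theorem 2.1.** *Let $X$ be a continuous vector field with an isolated zero at $0$ and $\operatorname{ind}X\neq1$. For every finite set $\mathcal F\subset\mathbb R[x]$, there exists $C\geqslant1$ with the following property. Every sufficiently small sphere centered at $0$ contains a point $x$ such that, for some $c>0$,*
$$\big|c^{-1}\partial_Xp(x)-p(x)\log|p(x)|\big|\leqslant C|p(x)|,\qquad\forall p\in\mathcal F.\tag{2.1}$$

To interpret (2.1), take $p,q\in\mathcal F$ that do not vanish at $x$. If $|p(x)/q(x)|>e^{2C}$, then $|p/q|$ is strictly increasing along $X$ at $x$. The proof compares $X$ with a set-valued vector field, which the next lemma provides.

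**Lemma 2.2.** *For every finite set $\mathcal F\subset\mathbb R[x]$, there exists $C\geqslant1$ such that*
$$W(x):=\Big\{w\in\mathbb R^n:\big|\langle\nabla p(x),w\rangle-p(x)\log|p(x)|\big|\leqslant C|p(x)|,\ \forall p\in\mathcal F\Big\}$$
*is nonempty for all $x\in B(0,1)$.*

*Proof.* We may discard the zero polynomial. Apply Hironaka's theorem [10] (see also [3, Section 4]) to the product of the elements of $\mathcal F$. It gives a proper surjective analytic map $\pi$ from an analytic manifold onto $\mathbb R^n$ such that, in suitable local coordinates $z$ around any point,
$$p\circ\pi(z)=z^{\alpha_p}u_p(z),\qquad\forall p\in\mathcal F.$$
Here $\alpha_p$ is a multi-index and $u_p$ is analytic and does not vanish. Finitely many compact coordinate boxes of this kind cover $\pi^{-1}(B(0,1))$.

On each box, consider the continuous vector field $\zeta(z):=(z_j\log|z_j|)_j$. Where no coordinate vanishes, we have
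$$\partial_\zeta(p\circ\pi)=(p\circ\pi)\Big(\sum_j\alpha_{p,j}\log|z_j|+\frac{\partial_\zeta u_p}{u_p}\Big)=(p\circ\pi)\Big(\log|p\circ\pi|-\log|u_p|+\frac{\partial_\zeta u_p}{u_p}\Big).$$
Let $C\geqslant1$ bound $\big|\partial_\zeta u_p/u_p-\log|u_p|\big|$ on all boxes and for all $p\in\mathcal F$. Then $D\pi(z)\zeta(z)\in W(\pi(z))$ where no coordinate vanishes. By continuity, this holds on the whole box. Surjectivity of $\pi$ concludes the proof. ∎

*Proof of Theorem 2.1.* Enlarge $\mathcal F$ so that it contains $x_1,\dots,x_n$ and $\|x\|^2$. Let $C$ and $W$ be given by Lemma 2.2. The map $W$ has nonempty convex values and a closed graph. It is bounded on $B(0,1)$ because $\mathcal F$ contains the coordinates.

Let $\Sigma$ be a sphere of radius $r<e^{-C/2}$, so small that $0$ is the only zero of $X$ in $B(0,r)$. Taking $p=\|x\|^2$ yields
$$2\langle x,w\rangle\leqslant r^2(\log r^2+C)<0,\qquad\forall x\in\Sigma,\ \forall w\in W(x).\tag{2.2}$$
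We must find $x\in\Sigma$ and $c>0$ with $X(x)\in cW(x)$. Suppose that there are none.

For each $x\in\Sigma$, the compact convex set $\{\theta X(x)-(1-\theta)w:\theta\in[0,1],\,w\in W(x)\}$ then excludes $0$. By separation, there is $u\in\mathbb R^n$ such that
$$\langle u,X(x)\rangle>0\quad\text{and}\quad\langle u,w\rangle<0,\quad\forall w\in W(x).\tag{2.3}$$
Since $W$ is bounded and has a closed graph, the same $u$ works at nearby points. A partition of unity thus gives a continuous map $u:\Sigma\to\mathbb R^n$ that satisfies (2.3) at every point.

By the first inequality in (2.3), the segment from $X(x)$ to $u(x)$ avoids $0$. By the second one and (2.2), so does the segment from $u(x)$ to $x$. Hence $X$ is homotopic to the identity on $\Sigma$ through nonvanishing maps. This gives $\operatorname{ind}X=1$, a contradiction. ∎

**Remark 2.3.** The homotopy argument is the classical one of Poincaré and Bohl. In the quasi-homogeneous setting it is applied with the Euler vector field in place of $W$ [12, 13]. Building comparison fields on a resolution is an idea of Palamodov [18], developed further by Burgos and Paternain [6]. Because we allow $W$ to be set-valued, the local fields need not be glued or descend to a continuous field.

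## 3 Asymptotic trajectories of polynomial vector fields

In this section, we pass from finitely many polynomials to all of them and obtain a trajectory.

**Theorem 3.1.** *Let $P$ be a polynomial vector field with an isolated zero at $0$ and $\operatorname{ind}P\neq1$. There exists $\gamma\in H^n\setminus\{0\}$ such that $\gamma'=P(\gamma)$ and $\gamma(t)\to0$ as $t\to\infty$.*

*Proof.* We first take a limit of the points given by Theorem 2.1 (step 1). We then check that the limit generates a pre-$H$-field in which the differential equation holds (step 2). Finally, we transfer this solution to $H$ (step 3).

**Step 1.** Let $\exp_m$ denote the $m$-fold iterate of $\exp$. For each finite $\mathcal F\subset\mathbb R[x]$, Theorem 2.1 provides $C_{\mathcal F}\geqslant1$, $c_{\mathcal F}>0$, and a point $x_{\mathcal F}$ that satisfy (2.1) with $X=P$. We choose the point so that
$$0<\|x_{\mathcal F}\|<1/\exp_{|\mathcal F|}(C_{\mathcal F}).\tag{3.1}$$

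Take an ultrafilter on the set of finite subsets of $\mathbb R[x]$ that contains $\{\mathcal F:\mathcal F\supset\mathcal F_0\}$ for every finite $\mathcal F_0$. Let $\mathbb R^*$ be the corresponding ultrapower of $\mathbb R$. It is an ordered field containing $\mathbb R$, to which $\exp$ and $\log$ extend. Let $C$, $c$, and $\xi$ be the classes of $(C_{\mathcal F})$, $(c_{\mathcal F})$, and $(x_{\mathcal F})$. Then
$$\big|c^{-1}\partial_Pp(\xi)-p(\xi)\log|p(\xi)|\big|\leqslant C|p(\xi)|,\qquad\forall p\in\mathbb R[x].\tag{3.2}$$

Define
$$\mathcal O^*:=\{a\in\mathbb R^*:|a|\leqslant\exp_m(C)\text{ for some }m\in\mathbb N\}.$$
This is a convex subring that contains $\mathbb R$ and $C$ and is closed under $\exp$. We use it to define $\preceq$ and $\prec$ on $\mathbb R^*$. By (3.1), we have $\xi\neq0$ and $\xi_j\prec1$ for all $j$.

**Step 2.** Let $K:=\mathbb R(\xi)\subset\mathbb R^*$, with the induced order and the ring $\mathcal O:=\mathcal O^*\cap K$. By (3.2), $p(\xi)=0$ implies $\partial_Pp(\xi)=0$. Hence $p(\xi)':=\partial_Pp(\xi)$ is a well-defined derivation on $\mathbb R[\xi]$, and it extends to $K$. It vanishes on $\mathbb R$ and satisfies $\xi'=P(\xi)$.

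Writing a nonzero $f\in K$ as $p(\xi)/q(\xi)$ and applying (3.2) to $p$ and $q$, we get
$$\Big|\frac{f'}{cf}-\log|f|\Big|\leqslant2C.\tag{3.3}$$

If $f>\mathcal O$, then $f\notin\mathcal O^*$. Thus $\log f>2C$, and $f'>0$ by (3.3). This proves (H1).

Next, let $f\preceq1$ and $0\neq g\prec1$. We have
$$|f'|/c\leqslant\big|f\log|f|\big|+2C|f|\leqslant1+f^2+2C|f|\in\mathcal O^*,\tag{3.4a}$$
$$|g'/g|/c\geqslant\log(1/|g|)-2C>\mathcal O^*.\tag{3.4b}$$
In both lines, the first inequality comes from (3.3); it is trivial in (3.4a) when $f=0$. The last inequality in (3.4b) holds because $1/|g|>\mathcal O^*$ and $\mathcal O^*$ is closed under $\exp$. It follows that $f'\prec g'/g$, which is (H2). Thus $K$ is a pre-$H$-field.

**Step 3.** By Theorem 1.4(a), $K$ has an $H$-closed extension $\widehat K$. Choose $\tau\in\widehat K$ with $\tau'=1$, and let $g:=\xi_1^2+\dots+\xi_n^2$. We have $0\neq g\prec1$. Since $P(0)=0$, we also have $g'=2\langle\xi,P(\xi)\rangle\preceq g$.

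If $\tau\preceq1$, then (H2) would give $1=\tau'\prec g'/g\preceq1$, which is absurd. So $1\prec\tau$, and applying (H1) to $-\tau$ rules out $\tau<0$. Consequently $\mathbb R(\tau)$, with the structure induced by $\widehat K$, is isomorphic over $\mathbb R$ to the subfield $\mathbb R(t)$ of $H$.

The sentence
$$\exists y\ \big(y\neq0,\quad y_1\prec1,\ \dots,\ y_n\prec1,\quad y'=P(y)\big)$$
has real parameters and holds in $\widehat K$, as witnessed by $\xi$. By Theorem 1.4(b) and (c), it holds in $H$. ∎

**Remark 3.2.** Describing nonoscillating solutions by valuations that obey l'Hôpital's rule goes back to Rosenlicht [20]. The role of Theorem 2.1 is to produce such a valuation from a topological hypothesis.

## 4 Approximation of trajectories by solutions in a Hardy field

In this section, we show that a trajectory in $H^n$ persists under perturbations of sufficiently high order. The required order depends only on $n$ and the Łojasiewicz exponent, and not on the trajectory. This matters because the trajectory will change with the degree of the Taylor polynomial.

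Throughout the section, $P$ is a polynomial vector field on $\mathbb R^n$ with $P(0)=0$. We assume that $\gamma\in H^n\setminus\{0\}$ satisfies
$$\gamma'=P(\gamma),\qquad\gamma(t)\to0,\qquad\|P(\gamma)\|\geqslant c\|\gamma\|^L\tag{4.1}$$
for some $c>0$ and some positive integer $L$.

**Theorem 4.1.** *Let $N\geqslant2nL$. Let $Z:[0,\infty)\times B(0,r)\to\mathbb R^n$ and $D_xZ$ be continuous. Suppose that $Z(t,0)=0$ and that, for some constant $C$,*
$$\|D_xZ(t,x)-DP(x)\|\leqslant C\|x\|^N\quad\text{for all }(t,x).\tag{4.2}$$
*Then $x'=Z(t,x)$ has a solution on some interval $[t_0,\infty)$ such that $x(t)-\gamma(t)=o(\|\gamma(t)\|)$ as $t\to\infty$.*

Let $\rho:=\|\gamma\|\in H$, which eventually decreases to $0$. Both $\gamma_j/\rho$ and $\gamma_j'/\rho'$ have limits, and these agree by l'Hôpital's rule. Hence $\|\gamma'\|/|\rho'|\to1$. By (4.1), for large $t$ we have
$$|\rho'/\rho|\geqslant(c/2)\rho^{L-1}\geqslant\rho^L.\tag{4.3}$$

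Given a large $t_0$ and $a\in\mathbb R$, let $E_a$ be the Banach space of continuous maps $f:[t_0,\infty)\to\mathbb R^n$ with
$$\|f\|_a:=\sup_{t\geqslant t_0}\|f(t)\|/\rho(t)^a<\infty.$$
We use the same notation for the norm of complex-valued functions. We first solve the linearized equation.

**Lemma 4.2.** *Let $A\in H^{n\times n}$ be bounded. For all but finitely many $b\in\mathbb R$, there exists $C_0>0$ with the following property. For every sufficiently large $t_0$, there is a linear operator $\mathcal S:E_{b+nL}\to E_b$ of norm at most $C_0$ such that $\eta=\mathcal Sf$ solves $\eta'=A\eta+f$.*

*Proof.* We make the system triangular (step 1), solve scalar equations (step 2), and substitute backward (step 3).

**Step 1.** Consider the differential module $H[i]^n$ with the operator $\nabla\eta:=\eta'-A\eta$, and let $\mathcal D$ be the ring of linear differential operators over $H[i]$. By the cyclic vector lemma [19, Chapter 2], this module is isomorphic to $\mathcal D/\mathcal D\Lambda$ for a monic operator $\Lambda$ of order $n$.

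Theorem 1.4(d) factors $\Lambda$ as $\Lambda_1\cdots\Lambda_n$. The submodules $\mathcal D\Lambda_{j+1}\cdots\Lambda_n/\mathcal D\Lambda$ then give subspaces $V_1\subset\dots\subset V_n=H[i]^n$ with $\dim V_j=j$ and $\nabla V_j\subset V_j$.

Since $H$ is real closed, the Gram–Schmidt process yields a unitary matrix $U$ over $H[i]$ whose first $j$ columns span $V_j$. Invariance of the $V_j$ means that
$$T:=U^*AU-U^*U'$$
is upper triangular. The entries of $U$ are bounded, so $U'\to0$ and $T$ is bounded. The substitution $\eta=Uw$ preserves norms and turns the equation into $w'=Tw+U^*f$.

**Step 2.** Let $\lambda\in H[i]$. Let $a\in\mathbb R$ differ from the limit of $\operatorname{Re}\lambda/(\rho'/\rho)$, and set $\kappa:=\operatorname{Re}\lambda-a\rho'/\rho$. By (4.3), there is $\delta>0$ such that eventually $\kappa$ has constant sign and $|\kappa|\geqslant\delta\rho^L$.

To solve $w'=\lambda w+h$, put $w=\rho^az$ and $\mu:=\lambda-a\rho'/\rho$. The equation becomes $z'=\mu z+\rho^{-a}h$, where $\operatorname{Re}\mu=\kappa$ and $|\rho^{-a}h|\leqslant\delta^{-1}\|h\|_{a+L}|\kappa|$. Define
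$$z(t):=\begin{cases}\displaystyle\int_{t_0}^te^{\int_s^t\mu}\,\rho(s)^{-a}h(s)\,ds&\text{if }\kappa<0,\\[3mm]\displaystyle-\int_t^\infty e^{-\int_t^s\mu}\,\rho(s)^{-a}h(s)\,ds&\text{if }\kappa>0.\end{cases}$$
In both cases, the integral of the modulus of the exponential against $|\kappa(s)|\,ds$ is at most $1$. We thus obtain a solution that is linear in $h$ and satisfies
$$\|w\|_a\leqslant\delta^{-1}\|h\|_{a+L}.\tag{4.4}$$

**Step 3.** Solve the equations
$$w_j'=T_{jj}w_j+\sum_{k>j}T_{jk}w_k+(U^*f)_j$$
in the order $j=n,\dots,1$, applying step 2 with $a=b+(j-1)L$. This excludes at most $n$ values of $b$.

Since $T$ is bounded and $\rho\leqslant1$, induction and (4.4) bound $\|w_j\|_{b+(j-1)L}$ by a constant multiple of $\|f\|_{b+nL}$. The constant does not depend on $t_0$. As $A$ and $f$ are real, we may take $\mathcal Sf:=\operatorname{Re}(Uw)$. ∎

*Proof of Theorem 4.1.* Apply Lemma 4.2 to $A:=DP(\gamma)$ with an admissible $b\in(nL,nL+1)$. Note that $1<b\leqslant N$ and $b+nL<N+1$. The function $x=\gamma+\eta$ is a solution if and only if $\eta'=A\eta+R(t,\eta)$, where
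$$R(t,\eta):=Z(t,\gamma(t)+\eta)-P(\gamma(t))-A(t)\eta.$$

By (4.2), there is a constant $C_1$ such that, for large $t$ and $\|\eta\|\leqslant\rho(t)^b$,
$$\|R(t,0)\|\leqslant C_1\rho^{N+1},\qquad\|D_\eta R(t,\eta)\|\leqslant C_1(\rho^N+\|\eta\|)\leqslant2C_1\rho^b.$$
Hence, for $\eta,\tilde\eta$ in the closed unit ball of $E_b$,
$$\|\mathcal SR(\cdot,0)\|_b\leqslant C_0C_1\rho(t_0)^{N+1-b-nL},\tag{4.5a}$$
$$\|\mathcal SR(\cdot,\eta)-\mathcal SR(\cdot,\tilde\eta)\|_b\leqslant2C_0C_1\rho(t_0)^{b-nL}\|\eta-\tilde\eta\|_b.\tag{4.5b}$$

Both exponents of $\rho(t_0)$ are positive. For large $t_0$, the map $\eta\mapsto\mathcal SR(\cdot,\eta)$ is therefore a contraction of the unit ball into itself. Its fixed point gives a solution with $\|x-\gamma\|\leqslant\rho^b=o(\rho)$. ∎

**Remark 4.3.** Unitary triangularization of linear systems is a classical device of Perron. Performing it over $H[i]$ ensures that the real parts of the diagonal entries do not oscillate, which is what step 2 needs.

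## 5 Necessary conditions for stability

In this section, we prove the main results, first in continuous time and then in discrete time.

**Theorem 5.1.** *Let $X$ be an analytic vector field near $0\in\mathbb R^n$ with an isolated zero at $0$. More generally, let $X$ be of class $C^{2nL+1}$ and satisfy the Łojasiewicz inequality with exponent $L$.*

*(a) If $\operatorname{ind}X\neq1$, then there is a nonconstant trajectory such that $x(t)\to0$ and $x(t)/\|x(t)\|$ converges as $t\to+\infty$.*

*(b) If $\operatorname{ind}X\neq(-1)^n$, then there is such a trajectory as $t\to-\infty$.*

*In particular, if $0$ is stable, then $\operatorname{ind}X=(-1)^n$. If $n$ is odd, then a nonconstant trajectory converges to $0$ in forward or backward time.*

*Proof.* Let $P$ be the Taylor polynomial of $X$ of degree $N:=2nL$. By Lemma 1.2(a), $P$ satisfies the Łojasiewicz inequality with exponent $L$ and has the same index as $X$.

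If this index is not $1$, then Theorem 3.1 gives $\gamma$ satisfying (4.1). By Taylor's theorem, $Z(t,x):=X(x)$ satisfies (4.2). Theorem 4.1 then gives a trajectory $x=\gamma+o(\|\gamma\|)$ of $X$. It is nonzero and tends to $0$. Its direction converges because that of $\gamma$ does. This proves (a), and (b) is (a) applied to $-X$.

A trajectory as in (b) passes through points arbitrarily close to $0$ and later reaches a fixed nonzero point, so $0$ is unstable. If $n$ is odd, the index cannot equal both $1$ and $(-1)^n$. ∎

**Theorem 5.2.** *Let $F$ be an analytic map near $0\in\mathbb R^n$ with an isolated fixed point at $0$. More generally, let $F$ be $C^\infty$ and let $\mathrm{id}-F$ satisfy the Łojasiewicz inequality. If $0$ is stable, then $\operatorname{ind}(\mathrm{id}-F)=1$.*

*Proof.* Suppose that $0$ is stable and that its index is not $1$. Let $L$ be a Łojasiewicz exponent and $N:=2nL$. We compare $F$ with the flow of a polynomial vector field (step 1), compute the index of that field (step 2), and construct a backward orbit that converges to $0$ (step 3). Local $C^1$ changes of coordinates preserve both the index and the Łojasiewicz inequality.

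**Step 1.** By stability, $DF(0)$ has no eigenvalue of modulus greater than one. Straighten a center manifold of class $C^{N+2}$ [7]. The remaining eigenvalues lie in the open unit disc, so Lemma 1.2(c) shows that restricting $F$ to this manifold does not change the index. After this restriction, $F$ is a local $C^{N+2}$ diffeomorphism in dimension at most $n$, and all eigenvalues of $DF(0)$ have modulus one.

Let $S$ be the semisimple part of $DF(0)$. The powers $S^k$, $k\in\mathbb Z$, are bounded. By Takens' normal form theorem [21], after a polynomial change of coordinates tangent to the identity,
$$F=S\circ\phi^{-1}+O(\|x\|^{N+1}).\tag{5.1}$$
Here $\phi^t$ is the local flow of a polynomial vector field $P$ such that $P(0)=0$, $DP(0)$ is nilpotent, and $P\circ S=SP$. Since $F$ is $C^{N+2}$, the derivative of the remainder in (5.1) is $O(\|x\|^N)$.

**Step 2.** The vector field $P$ is tangent to $V:=\ker(S-I)$, so $S\circ\phi^{-1}$ preserves $V$. On the complementary subspace $\operatorname{range}(S-I)$, the linear part of $\mathrm{id}-S\circ\phi^{-1}$ has eigenvalues $1-\lambda$ with $|\lambda|=1$ and $\lambda\neq1$. Its determinant there is thus positive.

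By Lemma 1.2(a) and (c), the restriction of $\mathrm{id}-\phi^{-1}$ to $V$ has index different from $1$ and satisfies the Łojasiewicz inequality with exponent $L$. In particular, $V\neq\{0\}$. For small $x\in V$, we have
$$x-\phi^{-1}(x)=\int_{-1}^0P(\phi^t(x))\,dt=M(x)P(x),\qquad M(x):=\int_{-1}^0D\phi^t(x)|_V\,dt.$$
The matrix $M(0)$ is unipotent. By Lemma 1.2(b), $P|_V$ has index different from $1$. It also satisfies the Łojasiewicz inequality with exponent $L$. Theorem 3.1 applied to $P|_V$ gives a trajectory $\gamma$ of $P$ that satisfies (4.1).

**Step 3.** For $k\in\mathbb N$, define
$$G_k:=S^{k+1}\circ F^{-1}\circ S^{-k},\qquad e_k:=\phi^{-1}\circ G_k-\mathrm{id}.$$
Since $S$ commutes with the flow, $e_k=S^k\circ e_0\circ S^{-k}$. By (5.1), $e_k(0)=0$ and $De_k(z)=O(\|z\|^N)$, uniformly in $k$.

Take a smooth function $\chi:[0,1]\to[0,1]$ that equals $0$ near $0$ and $1$ near $1$. For $t\in[k,k+1]$, the maps
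$$\Theta_t:=\phi^{t-k}\circ\big(\mathrm{id}+\chi(t-k)e_k\big)$$
are diffeomorphisms on a neighborhood of $0$ that does not depend on $t$ or $k$. They join the identity to $G_k$ and are generated by the vector field
$$Z(t,x):=P(x)+\chi'(t-k)\,D\phi^{t-k}\big(z+\chi(t-k)e_k(z)\big)\,e_k(z),\qquad z=\Theta_t^{-1}(x).$$
This field equals $P$ near integer times and satisfies the hypotheses of Theorem 4.1.

Let $x(\cdot)$ be the resulting solution. For large $k$, we have $x(k+1)=G_k(x(k))$ and $0\neq x(k)\to0$. The points $y_k:=S^{-k}x(k)$ are therefore nonzero, converge to $0$, and satisfy $F(y_{k+1})=y_k$. This contradicts stability. ∎

The hypotheses cannot simply be dropped. The smooth examples in [4, 13] show that an isolated zero is not enough without the Łojasiewicz inequality. Rotation about an axis in $\mathbb R^3$ has a non-isolated zero and no asymptotic trajectory. Rotation in the plane has index $1$ and no asymptotic trajectory either. We also note that the proof is not constructive: it does not locate the trajectory.

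### 5.1 Applications

We give three consequences. The first is the conjecture of Kozlov and Treschev.

**Corollary 5.3.** *Let $n$ be odd, and let $0$ be an isolated zero of an analytic vector field $X$ near $0\in\mathbb R^n$. If the local flow preserves a measure $m$ with a continuous positive density, then $0$ is unstable.*

*Proof.* Suppose that $0$ is stable. By Theorem 5.1, $\operatorname{ind}X=-1$, so a trajectory with $x(0)\neq0$ converges to $0$ in forward time. Take a small $\epsilon<\|x(0)\|$. By stability, there is an open ball around $0$ whose forward trajectories fill an open set $\Omega\subset B(0,\epsilon)$.

Let $\phi^t$ be the flow, and choose $T>0$ with $x(T)\in\Omega$. There is an open neighborhood $V$ of $x(0)$, disjoint from $\Omega$, such that $\phi^T(V)\subset\Omega$. The sets $\phi^T(V)$ and $\phi^T(\Omega)$ are disjoint subsets of $\Omega$. Hence $m(V)+m(\Omega)\leqslant m(\Omega)<\infty$, which is impossible because $m(V)>0$. ∎

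The second concerns Kelvin's theorem, according to which a nondegenerate equilibrium with an odd number of unstable directions cannot be stabilized by gyroscopic or dissipative forces. We remove the nondegeneracy assumption.

**Corollary 5.4.** *Consider the system $M(q)\ddot q=-\nabla U(q)+\Gamma(q,\dot q)$ with analytic data, where $M(q)$ is positive definite and $\Gamma(q,0)=0$. If $0$ is an isolated critical point of $U$ and $\operatorname{ind}\nabla U\neq1$, then the equilibrium $(0,0)$ is unstable.*

*Proof.* In the variables $(q,v)=(q,\dot q)$, the vector field has an isolated zero. Deform $\Gamma$ linearly to $0$ and $M$ linearly to $I$. No new zero appears, so the index is that of $(v,-\nabla U(q))$. This map is the composition of $(\nabla U(q),v)$ with a linear map of determinant one. Its index is thus $\operatorname{ind}\nabla U\neq1$. Since the phase space has even dimension, Theorem 5.1(b) applies. ∎

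The third returns to first-order methods. We consider the momentum method studied in [16], with the gradient replaced by a general vector field, as occurs in games.

**Corollary 5.5.** *Let $V$ be an analytic vector field with an isolated zero at $0$ and $\operatorname{ind}V\neq1$. For every step size $\alpha>0$ and all $\beta,\theta\in\mathbb R$, the zero solution of*
$$x_{k+1}=x_k+\beta(x_k-x_{k-1})-\alpha V\big(x_k+\theta(x_k-x_{k-1})\big)$$
*is unstable.*

*Proof.* In the variables $(x,d)=(x_k,x_k-x_{k-1})$, the method iterates the analytic map $F(x,d)=(x+d^+,d^+)$, where $d^+:=\beta d-\alpha V(x+\theta d)$. The origin is an isolated fixed point.

Subtracting the first block of $\mathrm{id}-F$ from the second gives $(\alpha V(x+\theta d)-\beta d,\ d)$. By Lemma 1.2(b) and (c), $\operatorname{ind}(\mathrm{id}-F)=\operatorname{ind}V\neq1$. Theorem 5.2 concludes the proof. ∎
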